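# Mean-field universality for coalescing random walks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Start a random walk at every vertex of a graph and merge walks when they meet. We prove that the density of particles is asymptotic to $1/(\alpha t)$ on every ergodic unimodular network whose resistance to infinity has an $L\log^{1+\varepsilon}L$ moment. The constant $\alpha$ is a two-particle escape rate, and a first moment is not sufficient. On locally convergent finite graphs, a spectral condition gives the whole evolution, down to Kingman's coalescent and the exact coalescence time. The results cover supercritical percolation clusters in all dimensions $d\ge2$, supercritical Galton–Watson trees, and the giant components of Erdős–Rényi and power-law random graphs. The main tool is a density bound valid for every finite reversible chain.

## 1. Introduction

### Previous results

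Bramson and Griffeath [BG], using Sawyer's limit theorem for voter clusters [S], found the asymptotic density of coalescing walks on $\mathbb Z^d$. Van den Berg and Kesten [BK] rederived it for $d\ge3$ from a rate equation. Cox [C] obtained Kingman's coalescent on tori. Bertacchi and Borrello [BB] obtained it for finitely many particles on small worlds, with a time scale determined by the local limit of the graph. The general question is on which graphs this mean-field picture holds, and with what constant.

The best previous answers that I know are the following.

* Oliveira [O1] proved the Aldous–Fill conjecture that the mean coalescence time is at most a constant times the maximal hitting time. In [O2] he obtained Kingman's law for the coalescence time of rapidly mixing chains, in units of the meeting time.
* Hermon, Li, Yao and Zhang [HLYZ], answering questions of Durrett, proved the Bramson–Griffeath and Sawyer laws in two settings. One is configuration models and Galton–Watson trees with degrees in a bounded interval $[3,\bar d]$. The other is unimodular transitive graphs under transience assumptions. They left Poisson and power-law degrees open.
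* Koval, Peres and Trapman [KPT] determined the coalescence time of the Erdős–Rényi giant component up to constant factors.

### Setting

A *network* is a connected, locally finite graph $G=(V,E)$ with conductances $c(x,y)=c(y,x)>0$ on its edges and masses $m(x)>0$ on its vertices. Put $c(x)=\sum_yc(x,y)$. The walk jumps from $x$ to $y$ at rate $c(x,y)/m(x)$. On an unweighted graph, the *edge-driven* walk crosses each edge at rate one, so $m$ is constant. The *vertex-driven* walk jumps at total rate one, so $m$ is proportional to the degree.

A random rooted network $(G,o)$ is *unimodular* if it satisfies the mass transport principle
$$\mathbb E\sum_xF(G,o,x)=\mathbb E\sum_xF(G,x,o)\qquad(F\ge0);$$
see [AL]. Any finite network with a uniform root is unimodular. The network is *ergodic* if every event that does not depend on the root is trivial.

All networks below are unimodular, are normalised so that $\mathbb Em(o)=1$, and satisfy $\mathbb Ec(o)<\infty$, which excludes explosion. We write $\mathrm P,\mathrm E$ for probability and expectation given $G$, and $\mathbb P,\mathbb E$ when $G$ is averaged too. For $f(x)=f(G,x)$ put
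$$\langle f\rangle=\mathbb E[m(o)f(o)],\qquad \|f\|^2=\langle f^2\rangle .$$
The semigroup $P_t$ of the walk is self-adjoint for this inner product. Define
$$k_t(x,y)=\frac{p_t(x,y)}{m(y)},\qquad g_t(x)=\int_0^tk_{2s}(x,x)\,ds,\qquad \Phi_q(z)=z\log^q(e+z).$$
Then $R(x)=2g_\infty(x)$ is the effective resistance from $x$ to infinity. Let $\tau$ be the meeting time of two independent walks $X,Y$.

Construct the coalescing walks $\xi_t^x$ from Poisson arrows on directed edges. Put $\xi_t^A=\{\xi_t^x:x\in A\}$, $\xi_t=\xi_t^V$, and
$$u_t(x)=\mathrm P(x\in\xi_t)/m(x).$$
Thus $\langle u_t\rangle$ is the density of particles. On a finite network let $N_t=|\xi_t|$ and $\tau_{\rm coal}=\inf\{t:N_t=1\}$. This time has the law of the consensus time of the voter model started from distinct opinions. The sets
$$\zeta_t=\{x:\xi^x_t=o\},\qquad \hat\zeta_t=\{x:\xi_t^x=\xi_t^o\}$$
have the laws of the voters who hold the root's initial opinion and its current opinion, respectively.

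### New results

**Theorem A (universal density bound).** For $q>1$ and $K<\infty$ there is $C=C(q,K)$ with the following property. If $T,\gamma>0$ and $\langle\Phi_q(g_T/\gamma)\rangle\le K$, then
$$\langle u_T\rangle\le \frac{C\gamma}T,\qquad \Big\langle\Big(u_T-\frac{M\gamma}T\Big)_+\Big\rangle\le \frac{C}{(\log M)^{(q-1)/2}}\,\frac\gamma T\quad(M\ge2).$$
Consequently, for every $p>1$, every finite irreducible reversible chain with stationary law $\pi$ satisfies
$$\mathrm E\,\tau_{\rm coal}\le C_p\Big(\sum_x\pi(x)H(x)^p\Big)^{1/p},\tag{1}$$
where $H(x)$ is the mean hitting time of $x$ from $\pi$.

The case $p=\infty$ of (1) is Oliveira's theorem [O1].

**Theorem B (infinite networks).** Let $(G,o)$ be ergodic and transient, with $\langle m+c\rangle<\infty$. Then
$$\alpha=\mathbb E\Big[m(o)\sum_yc(o,y)\,\mathrm P_{o,y}(\tau=\infty)\Big]$$
lies in $(0,\infty)$, and the following hold.

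1. Under $\mathbb P$ biased by $m(o)$, the variable $m(\hat\zeta_t)/(\alpha t)$ converges in law to the distribution with density $xe^{-x}$.
2. If $\langle\Phi_q(R)\rangle<\infty$ for some $q>1$, then
$$\langle|\alpha t\,u_t-1|\rangle\to0 .$$
Moreover, the law of $m(\zeta_t)/(\alpha t)$ given $G$ and $\zeta_t\neq\emptyset$ converges in probability to the exponential law of mean one.
3. For every $q<1/2$ there is such a network, with bounded degrees and jump rates, for which $\langle\Phi_q(R)\rangle<\infty$ but $t\langle u_t\rangle\to\infty$.

Thus Sawyer's law needs no resistance moment, while the moment condition for the Bramson–Griffeath law is optimal up to the power of the logarithm. I do not determine the critical power, which lies in $[1/2,1]$.

**Theorem C (finite networks).** Let $G_n$ be networks with $n$ vertices that converge locally to a network as in Theorem B. Assume that the masses are bounded below and that $m(o)(m(o)+c(o))$ is uniformly integrable. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of minus the generator. Suppose that for some $q>1$,
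$$\sup_n\frac1n\sum_{i\ge1}\Phi_q(1/\lambda_i)<\infty .\tag{S}$$

1. If $1\ll a_n\le b_n\ll n$, then $\sup_{a_n\le t\le b_n}|\alpha tN_t/n-1|\to0$ in probability.
2. The finite-dimensional distributions of $(N_{nt/2\alpha})_{t>0}$ converge to those of the number of blocks in Kingman's coalescent started from infinity. Also $\mathrm E\,\tau_{\rm coal}\sim n/\alpha$.

The method also reaches the critical dimension.

**Theorem D.** Consider a sequence of networks with $m\equiv1$ and $c(x)\le\Delta$ for a fixed $\Delta$, together with times $T\to\infty$ and numbers $\gamma>0$. Suppose that for all fixed $\delta\in(0,1]$ and $\eta>0$,
$$\mathbb E\big[(\gamma+g_T(o))^2;\ |g_{\delta T}(o)-\gamma|>\eta\gamma\big]\to0.\tag{2}$$
Then $\langle|Tu_T/(2\gamma)-1|\rangle\to0$. In particular, if the networks are transitive, finite or infinite, then
$$Tp_T(o,o)\ll\int_0^Tp_t(o,o)\,dt\quad\Longrightarrow\quad \mathrm P(o\in\xi_T)\sim\frac1T\int_0^Tp_t(o,o)\,dt.\tag{3}$$

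No transience is assumed in (3).

**Corollary E.**

1. Theorem B(1,2) holds for both standard walks on the infinite cluster of supercritical bond percolation on $\mathbb Z^d$, $d\ge3$. For $d=2$ and the edge-driven walk,
$$\frac t{\log t}\,\mathrm P(0\in\xi_t)\to\frac1{2\pi\sigma^2\theta_p}\quad\text{in }L^1,$$
given that $0$ is in the cluster. Here $\theta_p$ is the density of the cluster and $\sigma^2$ is the diffusivity.
2. Let $D$ be a degree distribution with $\mathbb ED<\infty$ and $\mathbb ED(D-2)\in(0,\infty]$. Theorem B(1,2) holds for the edge-driven walk on the unimodular Galton–Watson tree conditioned to be infinite. If $\mathbb ED^2<\infty$, it also holds for the vertex-driven walk.
3. Take configuration models whose empirical degree distributions converge to such a $D$ and have bounded $p$-th moments for some $p>1$. The conclusions of Theorem C hold in probability for the edge-driven walk on the giant component, with $n$ the size of that component. If the squared degrees are uniformly integrable, they also hold for the vertex-driven walk. They hold for both walks on the Erdős–Rényi giant with any fixed mean degree greater than one.

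The new step is Theorem A. It rests on a dichotomy: a dense population must either coalesce or spread out, and spreading out uses up entropy. This deals with traps and hubs without any bound that is uniform over vertices. We then justify the rate equation $u'=-\alpha u^2$, in the spirit of [BK], from a law of large numbers for a single path.

## 2. Two tools

Call a random set $A$ *admissible* if it is obtained from $V$ by finitely many operations of two kinds:

* running the coalescing walks for a fixed time;
* thinning independently, with retention probabilities of the form $f(G,x)$.

Write $\mu(x)=\mathrm P(x\in A)$ and call $v=\mu/m$ the *density* of $A$. Let $v_t$ be the density of $\xi_t^A$, built with fresh arrows. A union bound and reversibility give
$$v_t\le P_tv.\tag{4}$$
By Jensen's inequality, $\langle F(v_t)\rangle$ is therefore nonincreasing in $t$ for every increasing convex $F$.

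The following negative dependence goes back to Arratia [Ar] and to [BK].

**Lemma 1.** If $A$ is admissible and $S$ is finite, then $\mathrm P(S\subset A)\le\prod_{x\in S}\mu(x)$. Hence
$$J(x,y):=\mu(x)\mu(y)-\mathbf 1_{x\ne y}\mathrm P(x,y\in A)\ge0 .$$
Moreover, for all $h\ge0$,
$$\sum_{x,y}J(x,y)h(x)h(y)\le\sum_x\mu(x)h(x)^2.\tag{5}$$

*Proof.* Put $F(B)=\mathrm P(A\cap B\neq\emptyset)$. We show that both operations preserve the following property: for disjoint $B_1,\dots,B_j$, the probability that $A$ meets every $B_i$ is at most $\prod_i F(B_i)$. For thinning, condition on the retained sites and use their independence in disjoint sets.

For the evolution, first let $G$ be finite. The preimages of the $B_i$ under $x\mapsto\xi_t^x$ have the law of disjoint sets evolving in a single voter model. At each update, at most one set loses a point and at most one other set gains it.

Apply the joint generator to a product $\prod_i F_i(B_i)$ of nonnegative increasing functions. The result differs from that for independent voter models only by terms $\Delta F_i\,\Delta F_l\prod_{r\ne i,l}F_r\le0$. The independent semigroup preserves such products, and the joint process preserves disjointness. Duhamel's formula therefore bounds the joint expectation of $\prod_i F(B_i)$ by the product of the expectations, as required.

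For infinite $G$, first restrict $A$ to a finite set and approximate by finite subnetworks, using non-explosion. Then let the finite set increase to $V$.

For finitely supported $h$, inequality (5) says that $\operatorname{Var}\sum_{x\in A}h(x)\ge0$. Monotone convergence gives the general case. ∎

The second tool is a version of the usual killing construction. Give the points of $A$ independent uniform labels. *Kill* $x$ when $\xi^x$ first meets some $\xi^y$ with $y\in A$ of smaller label. Let $X^x$ follow $\xi^x$ until that time and follow private independent arrows afterwards.

Living particles occupy distinct sites, so no two of these paths ever use the same Poisson clock at the same time. Given $G$ and $A$, the $X^x$ are therefore independent walks. By construction:

> If $X^x$ and $X^y$ meet by time $t$, where $x\neq y$, then at least one of $x,y$ is killed by time $t$. $\quad(\ast)$

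Mass transport gives $\mathbb E|\zeta_t|=1$. So every coalesced class is finite and has exactly one living member. A second mass transport gives
$$\mathbb P(o\in A,\ o\text{ is killed by time }t)=\langle v\rangle-\langle v_t\rangle.\tag{6}$$

## 3. Proof of Theorem A

Fix $T$ and put
$$\Gamma(a)=\sup\{\langle\chi g_T\rangle:0\le\chi\le1,\ \langle\chi\rangle\le a\}.$$

**Lemma 2 (coalesce or spread).** Let $A$ be admissible with density $v$. Let $0\le f\le\sqrt v$, $B=\{f>0\}$ and $0<s\le T$. Then
$$\|f\|^2\le2\big(\|f\|^2-\|P_{2s}f\|^2\big)+4\big(\langle v\rangle-\langle v_{2s}\rangle\big)+\frac{4\Gamma(\langle\mathbf 1_B\rangle)}s .$$

*Proof.* Write $\Gamma=\Gamma(\langle\mathbf 1_B\rangle)$. Let $h=f/v$ on $B$ and $h=0$ elsewhere, so that $\mu h=mf$ and $\mu h^2\le m\mathbf 1_B$. For distinct $x,y\in A$ define
$$Z_{xy}=\frac{h(x)h(y)}s\int_s^{2s}\frac{\mathbf 1\{X_r^x=X_r^y\}}{m(X^x_r)}\,dr .$$
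Set $Z_{xy}=0$ for all other pairs, and let $Z_x=\sum_yZ_{xy}$.

*First moment.* The integrand has mean $k_{2r}(x,y)=\sum_zm(z)k_r(x,z)k_r(y,z)$. Moving the root to $z$ by mass transport gives
$$\mathbb EZ_o=\frac1s\int_s^{2s}\Big(\|P_rf\|^2-\mathbb E\Big[m(o)\sum_{x,y}J(x,y)h(x)k_r(x,o)h(y)k_r(y,o)\Big]\Big)dr .$$
By (5) and mass transport, the subtracted term is at most $\langle\mathbf 1_Bk_{2r}(\cdot,\cdot)\rangle$. Return probabilities decrease in time, so $k_{2r}(x,x)\le g_s(x)/s$ for $r\geq s$. Hence
$$\mathbb EZ_o\ge\|P_{2s}f\|^2-\Gamma/s.\tag{7}$$

*Second moment.* By Lemma 1 and Jensen's inequality, the terms $Z_{oy}Z_{oy'}$ with $y\ne y'$ contribute at most
$$\mathbb E\Big[m(o)\,\mathrm E_o\Big(\frac1s\int_s^{2s}P_rf(X_r)\,dr\Big)^2\Big]\le\|f\|^2 .$$
In $Z_{oy}^2$, apply the Markov property at the earlier of the two integration times. Since $\sum_ym(y)k_r(y,z)=1$, these terms contribute at most
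$$\frac2{s^2}\int_s^{2s}\langle\mathbf 1_BP_rg_s\rangle\,dr=\frac2{s^2}\int_s^{2s}\langle g_sP_r\mathbf 1_B\rangle\,dr\le\frac{2\Gamma}s .$$
Thus $\mathbb EZ_o^2\le\|f\|^2+2\Gamma/s$.

*Conclusion.* By $(\ast)$, every pair with $Z_{xy}>0$ has a member killed by time $2s$. Mass transport, the inequality $2ab\le a^2/2+2b^2$, and (6) give
$$\mathbb EZ_o\le2\,\mathbb E[Z_o;\ o\text{ is killed by time }2s]\le\tfrac12\|f\|^2+\Gamma/s+2\big(\langle v\rangle-\langle v_{2s}\rangle\big).$$
Combine this with (7). ∎

For $0<a<b$, let $\bar z$ be the point of $[a,b]$ nearest to $z$, and put $\varphi(z)=\sqrt{\bar z}-\sqrt a$. Define $\psi$ by $\psi(0)=\psi'(0)=0$ and $\psi''(z)=z^{-1}\mathbf 1_{[a,b]}(z)$. Then $\psi$ is increasing and convex, and $\psi(z)\le z\log(b/a)$.

**Lemma 3 (spreading costs entropy).** For $f=\varphi(v)$,
$$\|f\|^2-\|P_tf\|^2\le\langle\psi(v)\rangle-\langle\psi(v_t)\rangle .$$

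*Proof.* For $y,z\ge0$, Taylor's formula gives
$$\psi(y)-\psi(z)-\psi'(z)(y-z)=\int_{\bar z}^{\bar y}\frac{y-r}r\,dr\ge\bar y\log\frac{\bar y}{\bar z}-\bar y+\bar z\ge(\varphi(y)-\varphi(z))^2 .$$
Take $z=P_tv(x)$ and $y=v(X_t)$, and average under $\mathrm P_x$. This gives
$$P_t\psi(v)-\psi(P_tv)\ge P_t(f^2)-(P_tf)^2 .$$
Apply $\langle\cdot\rangle$ and use (4). ∎

*Proof of Theorem A.* Fix $t\le T$ and $\beta\ge\max(\langle u_t\rangle,\gamma/t)$. The function $F(r)=2\langle\psi(u_r)\rangle+4\langle u_r\rangle$ is nonnegative and nonincreasing, so
$$\int_t^{2t}\big(F(r)-F(r+2s)\big)\,dr\le2sF(t).$$
Also $\langle\mathbf 1\{u_r>a\}\rangle\le\beta/a$ for $r\ge t$. For $0<s\le t$, Lemmas 2 and 3 therefore give
$$\frac1t\int_t^{2t}\|\varphi(u_r)\|^2dr\le\frac{4s\beta}t\Big(\log\frac ba+2\Big)+\frac{4\Gamma(\beta/a)}s.\tag{8}$$

We apply this to the bands $[a,b]=[\theta_i,\theta_{i+1}]$, where $\theta_i=2^{2^i-4}\beta$ for $i\ge0$. Call the corresponding functions $\varphi_i$. For every $z>0$, splitting according to whether $g_T\le z\gamma$ shows that
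$$\Gamma(a)\le\gamma\big(az+K\log^{-q}(e+z)\big).$$
Taking $z=2^{2^{i-1}}$ gives $\Gamma(\beta/\theta_i)\le C\gamma2^{-iq}$. In band $i$ use the time step
$$s=t\,(\gamma/\beta t)^{1/2}\,2^{-i(q+1)/2}\le t .$$
Since $\log(\theta_{i+1}/\theta_i)\le2^i$, the right side of (8) is then at most $C(\beta\gamma/t)^{1/2}2^{-i(q-1)/2}$.

Now $\sum_{i\ge j}\varphi_i(z)=(\sqrt z-\sqrt{\theta_j})_+$ and $(z-2\theta_j)_+\le2(\sqrt z-\sqrt{\theta_j})_+^2$. Sum over $i\ge j$ by Minkowski's inequality. Since $\langle(u_r-2\theta_j)_+\rangle$ is nonincreasing in $r$, we obtain
$$\langle(u_{2t}-2\theta_j)_+\rangle\le C\,2^{-j(q-1)/2}(\beta\gamma/t)^{1/2}.\tag{9}$$

For $j=0$ this gives
$$\langle u_{2t}\rangle\le\beta/4+C(\beta\gamma/t)^{1/2}\le\beta/3+C'\gamma/t .$$
Take $\beta=\langle u_t\rangle+\gamma/t$. The finite number $U=\sup_{t\le T}t\langle u_t\rangle$ then satisfies $U\le\frac23U+C\gamma$. This proves the first bound.

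For the second, use (9) with $t=T/2$, $\beta=C\gamma/T$, and the largest $j$ such that $2\theta_j\le M\gamma/T$. Then $2^j\asymp\log M$. If there is no such $j$, then $M$ is bounded and the first bound suffices.

For (1), take $m=n\pi$, where $n=|V|$. The identity $\pi(x)H(x)=\int_0^\infty(p_t(x,x)-\pi(x))\,dt$ gives $g_T\le(T+H)/n$. With $T=\|H\|_{L^p(\pi)}$ and $\gamma=T/n$, the first bound yields $\mathrm EN_T\le C_p$. The worst-case mean meeting time is at most $C(t_{\rm mix}+\sum_x\pi(x)H(x))$ by [A, Proposition 2], and $t_{\rm mix}\le C\sum_x\pi(x)H(x)$ by [AF, Chapter 4]. So each remaining merger takes mean time at most $CT$. ∎

## 4. The rate equation

For a path $X$, define the mass that it sweeps up:
$$W_t(X)=\sum_ym(y)\,\mathrm P_y(Y_r=X_r\text{ for some }r\le t),\qquad w_t(x)=\mathrm E_xW_t(X).$$
Reversibility makes $W_t$ invariant under time reversal of the path. Invariance of $m$ gives
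$$W_{t+s}(X)\le W_t(X)+W_s(X_{t+\cdot}).$$

**Proposition 4.** Consider a sequence of networks and of numbers $T,\rho>0$. Suppose that for every fixed $\delta\in(0,1]$:

* (H1) $\langle|\rho w_{\delta T}-2\delta|\rangle\to0$;
* (H2) $\limsup\langle\mathrm E[\rho W_{\delta T}\wedge(\rho W_{\delta T})^2]\rangle\le C\delta^2$, with $C$ independent of $\delta$;
* (H3) $\langle1\wedge\rho^{-1}k_{\delta T}(\cdot,\cdot)\rangle\to0$.

Then the following hold.

(a) Fix $\lambda>0$. If admissible sets have densities $v\le\lambda\rho$ with $\langle v\rangle/\rho\to\lambda$, then $\langle|v_T/\rho-\lambda/(1+\lambda)|\rangle\to0$.

(b) If $\langle\Phi_q(g_T/\rho T)\rangle$ is bounded for some $q>1$, then $\langle|u_T/\rho-1|\rangle\to0$.

*Proof.* Put $s=\delta T$ and $\theta=\lambda\rho$. For $\delta<1/(2\lambda)$ let $z_0=\lambda$ and $z_{j+1}=z_j-\delta z_j^2$. This is Euler's scheme for $z'=-z^2$, whose solution is $\lambda/(1+\lambda t)$.

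**Upper bound.** We claim that
$$v\le\lambda\rho\quad\Longrightarrow\quad\limsup\langle v_{tT}\rangle/\rho\le\lambda/(1+\lambda t)\qquad(0<t\le1).\tag{10}$$

Join distinct $x,y\in A$ if $X^x$ and $X^y$ meet by time $s$. Let $d$ be the degree of $o$ in this graph, with $d=0$ if $o\notin A$. By mass transport, $o$ lies in an isolated edge with probability at least $\mathbb Ed-2\mathbb E[d;d\ge2]$. By $(\ast)$, every isolated edge contains a killed particle. Hence
$$\langle v\rangle-\langle v_s\rangle\ge\tfrac12\mathbb Ed-\mathbb E[d;d\ge2].\tag{11}$$

Given $G$ and the path from $o$, Lemma 1 bounds the means of $d$ and $d(d-1)$ by $\mu(o)\theta W_s$ and $\mu(o)(\theta W_s)^2$. So (H2) gives
$$\mathbb E[d;d\ge2]\le(C_\lambda\delta^2+o(1))\rho.\tag{12}$$

Let $M_s(x,y)=\mathrm P_{x,y}(\tau\le s)$ and
$$Q(f,f')=\mathbb E\Big[m(o)f(o)\sum_ym(y)f'(y)M_s(o,y)\Big].$$
Then $\mathbb Ed=Q(v,v)-\mathbb E\sum_yJ(o,y)M_s(o,y)$.

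Since $M_s(x,y)=\mathrm P(\xi_s^x=\xi_s^y)$, mass transport gives $Q(f,f)=\mathbb E(\sum_{x\in\zeta_s}m(x)f(x))^2\ge0$. Taking $f=v-\langle v\rangle$ and using (H1),
$$Q(v,v)\ge2\langle v\rangle\langle vw_s\rangle-\langle v\rangle^2\langle w_s\rangle=2\delta\langle v\rangle^2/\rho+o(\rho).\tag{13}$$

To bound the correlation term, let $r=\varepsilon T$ and use
$$M_s(x,y)\le M_r(x,y)+\sum_{x',y'}p_r(x,x')p_r(y,y')M_s(x',y').$$
Put $J_r(x',y')=\sum_{x,y}J(x,y)k_r(x,x')k_r(y,y')$. Clearly $J_r\le\theta^2$. Inequality (5) with $h=k_r(\cdot,x')+k_r(\cdot,y')$ also gives
$$J_r(x',y')\le\theta\big(k_{2r}(x',x')+k_{2r}(y',y')\big).$$
Hence $J_r(x',y')\le\theta(\kappa(x')+\kappa(y'))$, where $\kappa(x)=\theta\wedge k_{2r}(x,x)$. By mass transport, (H1) and (H3),
$$\mathbb E\sum_yJ(o,y)M_s(o,y)\le\theta^2\langle w_r\rangle+2\theta\langle\kappa w_s\rangle=2\varepsilon\lambda^2\rho+o(\rho).$$
As $\varepsilon$ is arbitrary, this term is $o(\rho)$.

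By (4), the bound $v\le\theta$ persists in time, so we may repeat the step. By (11)–(13), the numbers $y_j=\langle v_{js}\rangle/\rho$ satisfy
$$y_{j+1}\le y_j-\delta y_j^2+C_\lambda\delta^2+o(1).$$
The map $y\mapsto y-\delta y^2$ is increasing and $1$-Lipschitz on $[0,\lambda]$. Thus $y_j\le z_j+C_\lambda j\delta^2+o(1)$. Take $\delta=t/j$ and let $j\to\infty$ to get (10).

**Lower bound.** We claim that
$$\langle(\lambda\rho-v)_+\rangle=o(\rho)\quad\Longrightarrow\quad\Big\langle\Big(\frac{\lambda\rho}{1+\lambda}-v_T\Big)_+\Big\rangle=o(\rho).\tag{14}$$

Thin $A$ to density $v\wedge\theta$. Let $n_x$ be the number of retained points $y$ with $\xi^y_s=x$. Then $\mathrm En_x=m(x)P_s(v\wedge\theta)(x)$. By Lemma 1 and time reversal,
$$\mathrm E\,n_x(n_x-1)\le\theta^2\sum_ym(y)\,\mathrm E_y[W_s;X_s=x]=\theta^2m(x)w_s(x).$$
Since $\mathbf 1\{n_x\ge1\}\ge n_x-\binom{n_x}2$, we get $v_s\ge P_s(v\wedge\theta)-\theta^2w_s/2$. By (H1) it follows that $\langle(z_1\rho-v_s)_+\rangle=o(\rho)$. Repeat with $z_1,z_2,\dots$ in place of $\lambda$, take $\delta=1/j$, and let $j\to\infty$. This proves (14).

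**Conclusion.** Together, (10) and (14) give (a).

For (b), note that $w_{\delta T}\ge m$ for every $\delta$. So (H1) forces $\rho m\to0$ in $\langle\cdot\rangle$-probability. Thus (14) applies to $v=u_0=1/m$ with every $\lambda$, and $\langle(\rho-u_T)_+\rangle=o(\rho)$.

For the other direction, thin $\xi_{\varepsilon T}$ to density $u_{\varepsilon T}\wedge(M\rho/\varepsilon)$. Apply (10) to the retained particles. The discarded particles add at most their initial mean density, which Theorem A bounds with $\gamma=\rho T$. Therefore
$$\limsup\frac{\langle u_T\rangle}\rho\le\frac1{1-\varepsilon}+\frac C{\varepsilon(\log M)^{(q-1)/2}} .$$
Let $M\to\infty$ and then $\varepsilon\to0$. ∎

## 5. Proofs of Theorems B and C

We first record what (S) gives. Let $(e_i)$ be eigenfunctions that are orthonormal in $\ell^2(m)$, and put $Z(x)=\sum_{i\ge1}e_i(x)^2/\lambda_i$. Then $g_T\le T/n+Z$. Since $\sum_im(x)e_i(x)^2=1$, Jensen's inequality gives
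$$\sum_x\Phi_q(m(x)Z(x))\le\sum_{i\ge1}\Phi_q(1/\lambda_i).$$
The masses are bounded below, so $m\Phi_q(Z)\le C\Phi_q(mZ)$. Hence
$$\sup_n\sup_{T\le n}\langle\Phi_q(g_T)\rangle<\infty.\tag{15}$$
Also $\langle g_T-g_r\rangle\le T/n+n^{-1}\sum_{i\ge1}e^{-2\lambda_ir}/\lambda_i$. For $1\ll T\ll n$, condition (S) therefore gives
$$\lim_{r\to\infty}\limsup_{n\to\infty}\langle1\wedge(g_T-g_r)\rangle=0.\tag{16}$$
On a fixed transient network, (16) holds for any $T=T_n\to\infty$ by dominated convergence.

The next lemma is an analogue of the Kesten–Spitzer–Whitman theorem on the range of a random walk.

**Lemma 5.** We have $0<\alpha<\infty$. Moreover $\langle\mathrm E|W_T/T-2\alpha|\rangle\to0$, both on $G$ as $T\to\infty$ and on $G_n$ when $1\ll T\ll n$.

*Proof.* Define a $\sigma$-finite measure on networks with two paths by
$$\Lambda=\mathbb E\Big[m(o)\sum_ym(y)\mathrm P_{o,y}\Big].$$
By mass transport and reversibility, $\Lambda$ is invariant under time shifts, time reversal and exchange of the paths. We have $\langle w_t\rangle=\Lambda(\tau\le t)$ and $\Lambda[F(X_r);X_r=Y_r]=\langle mF\rangle$. Decomposing at the last time the paths separate gives
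$$\langle w_t\rangle=\langle m\rangle+2\int_0^t\mathbb E\Big[m(o)\sum_yc(o,y)\mathrm P_{o,y}(\tau>r)\Big]dr.\tag{17}$$

*The infinite network.* By (17), $\langle w_t\rangle/t\to2\alpha\le2\langle c\rangle<\infty$. By ergodicity, the only $P_t$-invariant functions are constants. So $P_tf\to\langle f\rangle$ in $L^2$, and the network seen from the stationary walk is mixing. Kingman's subadditive ergodic theorem now gives $W_t/t\to2\alpha$ in $L^1$.

For an interval $I$ let $L(I)=\int_I\mathbf 1\{X_t=Y_t\}\,dt/m(X_t)$. Let $E_j$ be the event that the paths meet during $[j,j+1]$, and let $E_j'=\{L([j,j+1])>\eta\}\subset E_j$. On $G$ we have $\Lambda(E_0\setminus E_0')\to0$ as $\eta\to0$. For integer $T$, decomposing at the last $j<T$ for which $E_j'$ occurs gives
$$\langle w_T\rangle\ge T\,\Lambda\Big(E_0'\setminus\bigcup_{1\le j<T}E_j'\Big).\tag{18}$$
Transience implies $L([0,\infty))<\infty$ almost everywhere, so only finitely many $E'_j$ occur. Choose $\eta$ with $\Lambda(E_0')>0$. By shift invariance, the event that $E_0'$ is the last of them has positive measure. Thus (18) gives $\alpha>0$.

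*The finite networks.* Fix $r$. By (17) and uniform integrability, $\Lambda(\tau\le r)$ converges to its value on $G$. Local convergence handles the pairs of paths that stay in a fixed ball up to time $r$. Since the total masses converge, the other pairs with $\tau\le r$ have asymptotically small mass when the ball is large.

It follows that $W_r$ converges in law and in mean, and is therefore uniformly integrable. It also follows that $\limsup_n\Lambda(E_0\setminus E_0')\to0$ as $\eta\to0$.

Cut $[0,T]$ into intervals of length $r$ and use subadditivity. Letting $n\to\infty$ and then $r\to\infty$ gives $\langle\mathrm E(W_T/T-2\alpha)_+\rangle\to0$.

It remains to show that $\liminf\langle w_T\rangle/T\ge2\alpha$. We may take $T$ and $r$ to be integers. By (18),
$$\frac{\langle w_T\rangle}T\ge\Lambda\Big(E_0\setminus\bigcup_{1\le j<r}E_j\Big)-\Lambda(E_0\setminus E_0')-\Lambda\big(E_0,\ L([r,T])>\eta\big).$$
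The first term equals $\langle w_r\rangle-\langle w_{r-1}\rangle$, and its limit is at least $2\alpha$ by (17).

For the last term, use the Markov property at time $1$, Markov's inequality, the bound $2k_{t}(x,y)\le k_t(x,x)+k_t(y,y)$, and the symmetries of $\Lambda$. They bound it by
$$2\big\langle w_1\,\big(1\wedge\eta^{-1}(g_T-g_{r-1})\big)\big\rangle .$$
By (16) and the uniform integrability of $w_1$, this vanishes as $n\to\infty$ and then $r\to\infty$. Finally let $\eta\to0$. ∎

Take $\rho=1/(\alpha T)$. In both settings, Lemma 5 gives (H1) and (H2). Hypothesis (H3) follows from (16) and
$$\tfrac14\delta T\,k_{\delta T}(x,x)\le g_{\delta T/2}(x)-g_{\delta T/4}(x).\tag{19}$$

*Proof of Theorem B.* Put each $x$ in $A$ independently with probability $1-e^{-\lambda\rho m(x)}$. Then $m(o)v_T(o)=\mathrm E[1-e^{-\lambda\rho m(\zeta_T)}]$. Proposition 4(a) gives
$$\mathbb E\Big|\rho^{-1}\mathrm E\big[1-e^{-\lambda\rho m(\zeta_T)}\big]-\frac{\lambda\, m(o)}{1+\lambda}\Big|\to0.\tag{20}$$
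After averaging over $G$ we have convergent concave functions of $\lambda$, so their derivatives converge too. By mass transport,
$$\mathbb E\big[m(o)e^{-\lambda\rho m(\hat\zeta_T)}\big]=\mathbb E\big[m(\zeta_T)e^{-\lambda\rho m(\zeta_T)}\big]\to(1+\lambda)^{-2}.$$
This proves part 1.

Since $g_T\le R$, Proposition 4(b) gives the density in part 2. Dividing the quantity in (20) by $\rho^{-1}\mathrm P(\zeta_T\neq\emptyset)$ shows that the conditional Laplace transform tends to $1/(1+\lambda)$ in probability.

For part 3 we may assume $q>0$. Choose $\beta\in(1+q,3/2)$. Start with $\mathbb Z^3$, with unit masses and conductances. To each vertex $x_0$ attach a path $x_1,\dots,x_\ell$, where the lengths are independent and $\mathbb P(\ell\ge j)=j^{-\beta}$. Set
$$m(x_j)=c(x_{j-1},x_j)=2^{-j}.$$
Since $\mathbb E\ell<\infty$, we can root at a typical vertex and normalise $m$ and $c$ by a common constant. The resulting network is unimodular, ergodic and transient. We have $R(x_j)\le C2^j$, so $\langle\Phi_q(R)\rangle\le C\,\mathbb E\ell^{1+q}<\infty$.

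Inside a path, the walk jumps towards $x_0$ at rate $1$ and away from it at rate $1/2$. A fraction of order $t^{1-\beta}$ of all vertices $x_j$ lie farther than $3t+1$ from both ends of their path.

For such a vertex, the difference of the walks from $x_j$ and $x_{j+1}$ is a symmetric nearest-neighbour walk until they meet or reach an end. They reach an end by time $t$ with exponentially small probability. So with probability at least of order $t^{-1/2}$ they stay in the path and remain distinct.

Coalescing walks on a path keep their order, so different successful $j$ give different particles $\xi_t^{x_{j+1}}$. Thus $t\langle u_t\rangle\gtrsim t^{3/2-\beta}\to\infty$. ∎

*Proof of Theorem C.* By (15) and Proposition 4(b), $\mathrm EN_T\sim n/(\alpha T)$ along every sequence $1\ll T\ll n$. This convergence is therefore uniform on $[a_n,2b_n]$.

Lemma 1 gives $\operatorname{Var}N_t\le\mathrm EN_t$. On the grid $t_j=a_n(1+\varepsilon)^j\le2b_n$ we have $\sum_j1/\mathrm EN_{t_j}=O(b_n/n)$. Chebyshev's inequality and the monotonicity of $N_t$ prove part 1.

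For part 2, put $b=1+3\lambda_1^{-1}\log n$. Since $\Phi_q(1/\lambda_1)=O(n)$ and $q>1$, we have $b=o(n)$. From any starting point, the walk at time $b$ is within $O(n^{-2})$ of $\pi=m/n$ in total variation.

Choose $b\ll s\ll n$. Run a fixed number $k$ of independent stationary walks for a time $O(n)$. Cut time into blocks of length $s$, separated by gaps of length $b$.

* The blocks can be coupled with independent blocks, with error $O(1/n)$.
* By (17), some pair meets in some gap with probability $O(b/s)$.
* In one block, a given pair meets with probability $\langle w_s\rangle/n\sim2\alpha s/n$.
* Two given distinct pairs both meet in one block with probability at most $\langle\mathrm E(W_s/n)^2\rangle$. This is $o(s/n)$, by Lemma 5 and the bound $W_s\le n$.

In time units of $n/(2\alpha)$, the blocks in which the various pairs meet therefore converge to independent rate-one Poisson processes. Kill the walk of higher index whenever two living walks meet. The number $N^{(k)}$ of living walks then converges to the block count of Kingman's coalescent started from $k$.

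By monotonicity in the initial set, the process $N$ dominates $N^{(k)}$ for every $k$.

Conversely, Theorem A and (15) give $\mathrm EN_{\varepsilon n}\le C/\varepsilon$. Suppose $N_{\varepsilon n}\le k$. A time $b$ later, the particles form a subset of the positions of $k$ independent walks, and these are stationary up to an error $o(1)$. So, outside an event of probability $C/(\varepsilon k)+o(1)$, the process $N_{\varepsilon n+b+\cdot}$ is dominated by $N^{(k)}$.

Let $n\to\infty$, then $k\to\infty$, then $\varepsilon\to0$. This gives convergence of the finite-dimensional distributions.

In particular, $2\alpha\tau_{\rm coal}/n$ converges in law to the absorption time of Kingman's coalescent, which has mean $2$. Hence $\mathrm P(\tau_{\rm coal}>Cn)\le1/2$ for some $C$ and all large $n$. Monotonicity and the Markov property give $\mathrm P(\tau_{\rm coal}>jCn)\le2^{-j}$, so the means converge. ∎

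## 6. Proof of Theorem D

Put $\rho=2\gamma/T$. Since $g_T\ge\int_0^1e^{-2\Delta t}dt$, condition (2) forces $\gamma$ to stay bounded away from zero. It then shows that $\langle(g_T/\gamma)^2\rangle$ is bounded, which gives the hypothesis of Proposition 4(b). Together with (19), it also gives (H3).

Fix $\delta,\varepsilon\in(0,1]$ and $\eta\in(0,1)$. Put $s=\delta T$ and, for $F\ge0$,
$$\mathcal MF(x)=\sum_y\mathrm E_{x,y}[F(X_\tau);\tau\le s].$$
Then $\mathcal M1=w_s$. Under $\Lambda$, the paths come together at a site $z$ with intensity $2c(z)$. Hence $\langle\mathcal MF\rangle\le(1+2\Delta s)\langle F\rangle$.

We have $\sum_y\mathrm E_{x,y}L([0,t])=t$. The strong Markov property at $\tau$ therefore gives
$$\mathcal Mg_s\ge s,\qquad\mathcal Mg_{\varepsilon s}\le(1+\varepsilon)s .$$
Let $B$ be the set where $g_s$ or $g_{\varepsilon s}$ differs from $\gamma$ by more than $\eta\gamma$. Put $h=\mathcal M((1+g_T/\gamma)\mathbf 1_B)$. Then $\langle h\rangle=o(s/\gamma^2)$ by (2), and
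$$\frac s{(1+\eta)\gamma}-h\le w_s\le\frac{(1+\varepsilon)s}{(1-\eta)\gamma}+h .$$
Since $\varepsilon$ and $\eta$ are arbitrary, (H1) follows.

Expand $W_s^2$ as a sum over two independent walks that both meet $X$, and stop at the earlier meeting. This gives $\mathrm E_xW_s^2\le2\mathcal Mw_s(x)$. With $\varepsilon=1$ and $\eta=1/2$,
$$\langle\mathrm EW_s^2\rangle\le\frac{8s}\gamma\langle w_s\rangle+2(1+2\Delta s)\langle h\rangle=(8+o(1))\frac{s^2}{\gamma^2}.$$
This is (H2), so Proposition 4(b) applies.

For (3), take $\gamma=g_T(o)$ and $\delta<1/2$. By monotonicity, $p_{\delta T}(o,o)=O(\gamma/T)$. By hypothesis, $p_T(o,o)=o(\gamma/T)$. Return probabilities are log-convex in time, so $p_{2\delta T}(o,o)=o(\gamma/T)$. Hence $g_T-g_{\delta T}=o(\gamma)$, and the event in (2) is eventually empty. Finally,
$$2\gamma\sim2g_{T/2}(o)=\int_0^Tp_t(o,o)\,dt .\qquad ∎$$

## 7. Proof of Corollary E

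We use the standard facts that the infinite percolation cluster and the conditioned Galton–Watson tree are unimodular and ergodic [AL, LPP]. We also use that the giant in part 3 has linear size and converges locally in probability to that tree [H, Chapters 2 and 4].

### Percolation

For the edge-driven walk, Dario and Gu [DG, Theorem 1] provide a random time $\mathcal T$ with a stretched exponential tail such that
$$\big|p_t(0,0)-\theta_p^{-1}(2\pi\sigma^2t)^{-d/2}\big|\le Ct^{-d/2-1/4}\qquad(t\ge\mathcal T).$$

For $d\ge3$ this gives $R(0)\le C(1+\mathcal T)$. Resistance does not depend on the masses, so Theorem B applies to both walks.

For $d=2$ it gives
$$\Big|g_t(0)-\frac{\log t}{4\pi\sigma^2\theta_p}\Big|\le C(1+\mathcal T)\qquad(t\ge1).$$
So (2) holds with $\gamma=\log T/(4\pi\sigma^2\theta_p)$.

### Galton–Watson trees

Take the first child of the root with infinitely many descendants. Its descendants with infinite lines of descent form a supercritical Galton–Watson tree without leaves. That tree contains a binary tree whose edges are stretched by independent geometric lengths.

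The unit flow that splits equally at each branch point has energy with $L^2$ norm at most $C\sum_j2^j4^{-j}$. Thus $\mathbb E[R(o)^2\mid\deg o]$ is bounded, and Theorem B applies.

### Giant components

Let $n$ now be the number of vertices of the whole graph, and let $d_x$ be the degrees. It suffices to show that the average in (S) is tight. Theorem C can then be applied on the events where that average is bounded.

By the min–max principle, the edge-driven eigenvalues dominate the vertex-driven ones. So we consider only the latter. Following the idea of [BKW], we view the giant as an expander with small decorations. Below, $a$ denotes small positive constants.

**Step 1: decorations are small.** Call a vertex set *thin* if it induces a tree and at most two edges leave it. We claim that each vertex $x$ lies in a thin set of size $k+1$ with probability at most $Ce^{-ak}$.

Explore from $x$, at each step either pairing or discarding the oldest active half-edge. There are at most $(k+3)^2$ ways to choose at most two discarding steps among the first $k+2$. If the thin set exists, then for one of these choices the first $k$ pairings all find new vertices and leave at most two active half-edges.

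Since $\mathbb ED(D-2)>0$, there is $\varepsilon>0$ with the following property. During the first $\varepsilon n$ pairings, the increments of the number of active half-edges dominate i.i.d. bounded variables with positive mean. To see this, truncate the degrees at a large constant and count every other outcome as $-2$. A Chernoff bound proves the claim for $k\le\varepsilon n$.

Now let $k>\varepsilon n$. Except with probability $Ce^{-an}$, an exploration that continues has at least $an$ active half-edges throughout pairings $\varepsilon n/2,\dots,\varepsilon n$. Each of these pairings then closes a cycle with probability bounded below. This proves the claim.

Apply Markov's inequality to an exponential moment. With probability as close to one as we wish, for a suitable $C$,
$$\#\{x:x\text{ lies in a thin set of size at least }k\}\le Cne^{-ak}\quad\text{for all }k.\tag{21}$$

**Step 2: the kernel expands.** The *kernel* is obtained from the $2$-core by deleting cycle components and suppressing vertices of degree two. Let $\mathcal K$ be its set of vertices in the giant. If there are none, let $\mathcal K$ be a single vertex of the giant, chosen on its cycle if it has one.

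The components of the giant minus $\mathcal K$ are thin, and each is attached to $\mathcal K$. Call them *decorations*. By (21) with a large fixed $k$, we get $\sum_{x\in\mathcal K}d_x\ge an$. The maximal degree is $o(n)$, so $|\mathcal K|\to\infty$.

Given its $M$ half-edges, the kernel is a uniform matching, because permuting those half-edges is a bijection on configurations. All its degrees are at least three. Such a matching is an expander with high probability [GMS]. We recall the union bound.

Let $\mathsf h$ be the binary entropy function. At most $e^{M\mathsf h(k/M)/3}$ vertex sets have total degree $k\le M/2$. A given set of $i$ half-edges is matched within itself with probability at most $\binom Mi^{-1/2}$. For small $\varepsilon$, the expected number of sets with total degree $k$ and at most $\varepsilon k$ outgoing edges is therefore at most
$$Ck\,e^{k\mathsf h(\varepsilon)}(k/M)^{k/7}.$$
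The sum over $1\le k\le M/2$ tends to zero. So, with high probability, the kernel is connected, and by Cheeger's inequality its spectral gap is bounded below.

**Step 3: counting small eigenvalues.** For $\ell\ge2$ put $k=\lceil C_0\log\ell\rceil$, with $C_0$ large. Let $U$ consist of the vertices of degree greater than $\ell$, together with all decorations of size at least $k$. By the moment assumption and (21), $|U|\le Cn\ell^{-p}$.

Let $f$ vanish on $U$ and satisfy $\sum_{\mathcal K}f=0$. Write $\mathcal E(f)$ for the sum of $(f(x)-f(y))^2$ over the edges of the giant. Each kernel edge corresponds to a path that either has at most $k$ edges or has its interior in $U$. Step 2 and Cauchy–Schwarz give
$$\sum_{\mathcal K}f^2\le Ck\,\mathcal E(f).$$

A decoration $S$ of size less than $k$ has total degree at most $2k$. If it is attached at $y\in\mathcal K$, then
$$\max_Sf^2\le2f(y)^2+2k\,\mathcal E_S(f),$$
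where $\mathcal E_S$ counts only the edges touching $S$. If $f(y)\ne0$, at most $\ell$ decorations are attached at $y$. Summing over decorations,
$$\sum_xd_xf(x)^2\le C\ell k^2\,\mathcal E(f).$$

We imposed at most $|U|+1$ linear conditions on $f$. The min–max principle gives
$$\#\{i\ge1:1/\lambda_i>C\ell\log^2\ell\}\le Cn\ell^{-p}\qquad(\ell\ge2).$$
Since $p>1$, condition (S) follows.

Finally, an Erdős–Rényi graph given its degrees is a configuration model conditioned to be simple. With high probability, its empirical degree distribution is close to Poisson and has a bounded third moment. The probability of simplicity is then bounded below [J], so the conclusions transfer. ∎
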